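\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\SE}{\mathcal{S}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Trans}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}

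\title{Unbounded multiplicities of cusp forms on exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the multiplicities in the cuspidal spectrum of any group of exceptional type over a number field are unbounded. This was known in type $G_2$. The cause is local: certain pairs of discrete series have stable characters which are proportional but not equal. We obtain such pairs from Jacquet modules and Arthur's elliptic inner product formula, without constructing $L$-packets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Labesse and Langlands discovered that a representation can occur more than once in the cuspidal spectrum of an inner form of $\SL(2)$, cf. \cite{LL79}. Their formula became the model for the conjectures of Kottwitz and Arthur (\cite{Kot84}, \cite{Art89}). Let $G$ be a semisimple group over a number field $F$, and write $m(\Pi)$ for the multiplicity of an irreducible representation $\Pi$ in $L^2_{\mathrm{cusp}}(G(F)\backslash G(\A))$. The conjectures offer two reasons why $m(\Pi)$ may exceed one:
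\begin{itemize}
\item[(a)] Inequivalent global parameters may be equivalent at every place. This happens for $\SL(n)$ with $n\geq 3$, cf. \cite{Bla94} and \cite{Lap99}.
\item[(b)] The component group of a local parameter may be non-abelian, so that some members of the packet are indexed by representations of dimension greater than one.
\end{itemize}
The second effect accumulates from place to place. Gan, Gurevich and Jiang used it in \cite{GGJ02} to show that $m(\Pi)$ is \emph{unbounded} on the split group $G_2$; see also \cite{Gan05}. The conjectures predict the same for every exceptional group. To our knowledge this has not been proved for any group of type $F_4$, $E_6$, $E_7$ or $E_8$.

In this paper we prove it for all of them. Let $F$ be any number field, and let $G$ be a connected, absolutely almost simple $F$-group of exceptional type. We do not assume that $G$ is quasi-split, and it may be compact at infinity. Define a constant $d(G)$ by the table
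$$
\begin{array}{c|cccccc}
G & G_2 & F_4 & E_6\ \text{adjoint} & E_6\ \text{simply connected} & E_7 & E_8\\ \hline
d(G) & 2 & 3 & 2 & 3/2 & 2 & 6
\end{array}
$$
Recall that $G$ splits at infinitely many finite places, by the Chebotarev density theorem.

\begin{thm}\label{main}
Let $V$ be a finite set of finite places at which $G$ splits. There is a cuspidal automorphic representation $\Pi$ of $G(\A)$, with $\Pi_v$ in the discrete series for all $v\in V$, such that
$$
m(\Pi)\geq d(G)^{|V|}.
$$
In particular, the multiplicities in $L^2_{\mathrm{cusp}}(G(F)\backslash G(\A))$ are unbounded.
\end{thm}

The components $\Pi_v$ for $v\in V$ are explicit. Moreover, the inequality holds for almost all cusp forms with these components in a suitable tower of levels (Theorem \ref{density}). The proof is unconditional, and the only part of the stable trace formula it needs is the elliptic part.

The main local ingredient holds for every split semisimple group over every $p$-adic field. Let $\varphi:\SL_2(\C)\to\hat G$ have finite centralizer, and let $\pi(\varphi,\rho)$ be the associated Iwahori-spherical discrete series of Kazhdan and Lusztig. Write $\pi^{\st}$ for the average of the character of $\pi$ over elliptic stable classes. We show in Corollary \ref{ratio} that
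\begin{equation}\label{intro}
\pi(\varphi,\rho)^{\st}=\dim\rho\cdot\pi(\varphi,1)^{\st}.
\end{equation}
This would follow from the conjectural endoscopic character identities. Such identities are known for unipotent representations of $\mathrm{SO}(2n+1)$ (\cite{MW03}), for quasi-split symplectic and orthogonal groups (\cite{Art13}), and for regular supercuspidal packets when $p$ is large (\cite{FKS23}). In those cases the component groups are abelian. The group $G_2$ is treated in the recent preprint \cite{Tak26}. For the larger exceptional groups, Reeder proved the numerical counterpart of (\ref{intro}), in which stable characters are replaced by formal degrees (\cite{Ree00}).

Our examples differ from those of \cite{GGJ02}. Theirs are non-tempered, and they are constructed by an exceptional theta correspondence, which gives much finer information about them. Ours are expected to be tempered and non-endoscopic, and we find them by counting.

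The idea behind (\ref{intro}) is to compute everything \emph{except} the stable part. By a theorem of Arthur, the elliptic inner product of two discrete series is a sum of contributions from the elliptic endoscopic groups $H$, one of which is $G$ itself. Once the character of the Bernstein center is fixed, the multiplicity of $\pi(\varphi,\rho)$ in a virtual representation can be read off from the Jacquet module, and so from the values of the character on the split torus. There endoscopic transfer is a simple symmetrization, which the Lefschetz formula on the flag variety of $\hat G$ converts into the trace of $\rho$. By induction this determines the contribution of each $H\neq G$, and the contribution of $G$ is what remains. Combining Jacquet modules with elliptic inner products is familiar from the work of Arthur and M\oe glin on classical groups (\cite{Art13}, \cite{Moe14}). The point here is that nothing needs to be known about the members of the packet without Iwahori-fixed vectors. Globally, we use Kottwitz's observation that an Euler--Poincar\'e function at one place makes the trace formula stable (\cite{Kot88}). Then (\ref{intro}) turns into a relation between multiplicities. Non-tempered representations contribute an error term, which we remove by a limit multiplicity argument in the manner of \cite{DW78}.

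Section \ref{notation} sets up notation and states the results of Arthur that we use, and section \ref{kl} recalls the representations $\pi(\varphi,\rho)$. We compute Jacquet modules of transfers in section \ref{jacquet} and prove (\ref{intro}) in section \ref{stable}. This handles every type but $E_6$, for which we use a different Bernstein component in section \ref{esix}. Section \ref{traces} contains the comparison of traces, and Theorem \ref{main} is proved in section \ref{pf}.

\section{Notation and terminology}\label{notation}

Until the end of section \ref{esix}, $k$ is a finite extension of $\mathbb{Q}_p$ with residue field of size $q$, and $G$ is a \emph{split} semisimple group over $k$. We fix a Borel subgroup $B$ containing a split maximal torus $T$, with positive roots $R^+$ and Weyl group $W$. The dual objects are $\hat G\supset\hat B\supset\hat T$. Parabolic induction and Jacquet modules are normalized.

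\subsection{Characters}\label{chars}

A virtual representation $\Theta$ is a finite $\C$-linear combination of irreducible smooth representations of $G(k)$. We identify it with its character, and we put $\Phi_\Theta=|D_G|^{1/2}\Theta$, where $D_G$ is the Weyl discriminant. For a parabolic subgroup $P=MN$, let $r_P(\Theta)$ be the semisimplified Jacquet module. We abbreviate $r_B$ to $r$.

Call a semisimple $x\in M(k)$ \emph{contracting} for $P$ if its eigenvalues on $\mathrm{Lie}\,N$ have absolute value less than one and those on $\mathrm{Lie}\,M$ have absolute value one. For such $x$, regular in $G$, Casselman's theorem \cite{Cas77} says that
\begin{equation}\label{cass}
\Phi_\Theta(x)=\Phi_{r_P(\Theta)}(x).
\end{equation}

The elliptic inner product is
$$
\langle\Theta_1,\Theta_2\rangle=\sum_S|N_{G(k)}(S)/S(k)|^{-1}\int_{S(k)}\Phi_{\Theta_1}\overline{\Phi_{\Theta_2}},
$$
where $S$ runs over the conjugacy classes of elliptic maximal tori and $S(k)$ has volume one. Let $\EE(G)$ be the space of elliptic tempered virtual representations of \cite{Art93}. It consists of combinations of tempered representations, it contains the discrete series, and the inner product is positive definite on it. If $\Theta\in\EE(G)$ and $\pi$ is a discrete series, then $\langle\Theta,\pi\rangle$ is the coefficient of $\pi$ in $\Theta$. We write $\SE(G)\subset\EE(G)$ for the subspace of stable elements.

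Every discrete series $\pi$ has a pseudo-coefficient $f_\pi\in C_c^\infty(G(k))$, cf. \cite{Kaz86} and \cite[III.4]{SS97}. It has the following properties.
\begin{itemize}
\item Its trace is $1$ on $\pi$ and $0$ on all other irreducible tempered representations, and $f_\pi(1)>0$.
\item Its trace is $0$ on every irreducible representation whose cuspidal support differs from that of $\pi$. So it is nonzero on only finitely many irreducible representations.
\item Its orbital integral at a strongly regular $x$ is $\overline{\pi(x)}$ if $x$ is elliptic, and $0$ otherwise.
\end{itemize}

\subsection{Endoscopic data}\label{data}

We let $\e$ run over the equivalence classes of elliptic endoscopic data of $G$, and we call $\e$ \emph{split} if its endoscopic group $H$ is split. The split data correspond to the conjugacy classes of semisimple elements $s\in\hat G_{\ad}$ whose centralizer $C_s$ has semisimple identity component. The group $\hat H$ is the preimage of $C_s^\circ$ in $\hat G$, and the $L$-embedding is the inclusion $\hat H\times W_k\subset\hat G\times W_k$. We put
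$$
\Out(\e)=C_s/C_s^\circ,\qquad z(\e)=[Z(\hat H):Z(\hat G)].
$$
The group $\Out(\e)$ acts on $H$ by pinned automorphisms. We take $s$ in the image of $\hat T$. Then $T$ is a maximal torus of $H$, with Weyl group $W_H\subset W$ and positive roots $R_H^+\subset R^+$. The set
$$
W^H=\{w\in W: wR_H^+\subset R^+\}
$$
is a system of representatives for $W/W_H$.

\subsection{Transfer}\label{transfer}

The transfer of a stable virtual character $\Theta$ of $H$ is given, at strongly regular $x\in G(k)$, by
\begin{equation}\label{trans}
\Phi_{\Tr_\e\Theta}(x)=\sum_y\Delta(y,x)\Phi_\Theta(y).
\end{equation}
Here $y$ runs over the stable classes in $H(k)$ which match $x$, and $\Delta$ is the Langlands--Shelstad transfer factor without the term $\Delta_{IV}$. For split $\e$ we put $\SE(\e)=\SE(H)$. For other $\e$ the space $\SE(\e)$ is defined by means of a $z$-extension of $H$; all we need to know is that the sum (\ref{trans}) is empty when nothing matches $x$.

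Suppose $\e$ is split, and let $M\supset T$ be a Levi subgroup of $G$ whose roots are roots of $H$. Then $M$ is also a Levi subgroup of $H$. By descent, $x\mapsto\Delta(x,x)$ is a transfer factor for the trivial endoscopic datum of $M$, so it is constant on $M(k)$. We normalize $\Delta$ so that this constant is $1$ for $M=T$, and hence for all such $M$.

\begin{thm}[Arthur]\label{arthur}
The following holds.
\begin{itemize}
\item[(1)] $\Tr_\e$ maps $\SE(\e)$ into $\EE(G)$, and the images for distinct $\e$ are orthogonal. If $\e$ is split, then
$$
\langle\Tr_\e\Theta,\Tr_\e\Theta\rangle=z(\e)\sum_{a\in\Out(\e)}\langle a\Theta,\Theta\rangle.
$$
\item[(2)] For $\pi\in\EE(G)$ there is a unique $\pi^\e\in\SE(\e)$ with $\langle\Theta,\pi^\e\rangle=\langle\Tr_\e\Theta,\pi\rangle$ for all $\Theta\in\SE(\e)$. One has
$$
\langle\pi_1,\pi_2\rangle=\sum_\e\iota(\e)\langle\pi_1^\e,\pi_2^\e\rangle
$$
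with constants $\iota(\e)>0$. If $\e$ is split, then $\iota(\e)^{-1}=z(\e)|\Out(\e)|$.
\item[(3)] For the datum $s=1$ write $\pi^{\st}=\pi^\e$. On the elliptic set, $\pi^{\st}$ is the average of $\pi$ over the conjugacy classes in each stable class.
\end{itemize}
\end{thm}

\begin{proof}
These are Proposition 3.5 and Theorems 6.1 and 6.2 of \cite{Art96}, translated from cuspidal functions to their characters. The hypotheses made there hold by \cite{Wal97} and \cite{Ngo10}. See also \cite[I.4, XI.4]{MW16}.
\end{proof}

\begin{defn}
A \emph{linked pair of ratio $d>0$} is a pair $(\pi,\pi')$ of discrete series of $G(k)$ such that $\pi'^{\,\st}=d\cdot\pi^{\st}$.
\end{defn}

For such a pair, all strongly regular stable orbital integrals of $f_{\pi'}-df_\pi$ vanish.

\section{Discrete series after Kazhdan and Lusztig}\label{kl}

We identify $t\in\hat T$ with the unramified character of $T(k)$ which sends $\lambda(\varpi)$ to $\lambda(t)^{-1}$, for $\lambda\in X_*(T)=X^*(\hat T)$ and $\varpi$ a uniformizer. Given a homomorphism $\varphi:\SL_2(\C)\to\hat G$ we put
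$$
t_\varphi=\varphi\begin{pmatrix}q^{1/2}&0\\0&q^{-1/2}\end{pmatrix},\qquad u_\varphi=\varphi\begin{pmatrix}1&1\\0&1\end{pmatrix}.
$$
Let $\Omega_\varphi\subset\hat T$ be the $W$-orbit of elements conjugate to $t_\varphi$. By Malcev's theorem, $\Omega_\varphi$ determines $\varphi$ up to conjugacy. Let $A_\varphi$ be the component group of the centralizer of $\varphi$ in $\hat G_{\ad}$. We call $\varphi$ \emph{distinguished} if this centralizer is finite.

Let $\BB_\varphi$ be the variety of Borel subgroups $B'\subset\hat G$ containing $t_\varphi$ and $u_\varphi$. The image of $t_\varphi$ in $B'/[B',B']\simeq\hat T$ is a locally constant function of $B'$. This gives a decomposition $\BB_\varphi=\coprod_{\chi\in\Omega_\varphi}\BB_\varphi^\chi$, which is preserved by the centralizer of $\varphi$. These varieties have no homology in odd degrees (\cite{DLP88}). We call an irreducible representation $\rho$ of $A_\varphi$ \emph{geometric} if it occurs in $H_*(\BB_\varphi)$. The geometric representations are those attached to $u_\varphi$ by the Springer correspondence, and they include the trivial one.

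\begin{thm}[Kazhdan--Lusztig, Evens--Mirkovi\'c]\label{klem}
The following holds.
\begin{itemize}
\item[(1)] The irreducible tempered representations whose cuspidal support is a character $T(k)\to\R_{>0}$ are indexed by the conjugacy classes of pairs $(\varphi,\rho)$ with $\rho$ geometric. The representation $\pi(\varphi,\rho)$ has cuspidal support $\Omega_\varphi$, and it is a discrete series exactly when $\varphi$ is distinguished.
\item[(2)] $r(\pi(\varphi,\rho))=\sum_{\chi\in\Omega_\varphi}\dim\Hom_{A_\varphi}(\rho,H_*(\BB^\chi_\varphi))\cdot\chi$.
\item[(3)] For fixed $\varphi$, the $r(\pi(\varphi,\rho))$ are linearly independent.
\end{itemize}
\end{thm}

\begin{proof}
Part (1) is in \cite{KL87} for adjoint $G$ and in \cite{Ree02} in general. Part (2) is the character formula for standard modules, cf. \cite[8.2]{CG97}. By \cite{Lus89}, the representations in (1) correspond to simple modules over the graded Hecke algebra with equal parameters, compatibly with weights. The formal characters of those simple modules are linearly independent by \cite[Thm. 5.5]{EM97}, which gives (3).
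\end{proof}

For a virtual representation $\Theta$, let $r(\Theta)_\varphi$ be the part of $r(\Theta)$ supported on $\Omega_\varphi$.

\begin{cor}\label{read}
Let $\varphi$ be distinguished and $\Theta\in\EE(G)$. If $r(\Theta)_\varphi=\sum_\rho c_\rho\, r(\pi(\varphi,\rho))$, then $\langle\Theta,\pi(\varphi,\rho)\rangle=c_\rho$.
\end{cor}

\begin{proof}
Only the constituents of $\Theta$ with cuspidal support $\Omega_\varphi$ contribute to $r(\Theta)_\varphi$. They are tempered, so by (1) they are among the $\pi(\varphi,\rho)$. By (3) their coefficients are the $c_\rho$.
\end{proof}

\section{Transfer of Jacquet modules}\label{jacquet}

The first lemma is a special case of Hiraga's theorem that transfer commutes with Jacquet modules (\cite{Hir04}). We include the short proof.

\begin{lem}\label{jac}
Let $\Theta\in\SE(\e)$. If $\e$ is not split, then $r(\Tr_\e\Theta)=0$. If $\e$ is split, then
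$$
r(\Tr_\e\Theta)=\sum_{w\in W^H}w\cdot r(\Theta).
$$
\end{lem}

\begin{proof}
The elements of $T(k)$ which are contracting for $B$ form a semigroup generating $T(k)$, so it is enough to compare values at such an element $x$. If something in $H$ matches $x$, then $H$ has a split maximal torus. Together with (\ref{cass}) this proves the first claim. If $\e$ is split, the stable classes matching $x$ are those of the $w^{-1}x$ for $w\in W^H$. These elements are contracting for the standard Borel subgroup of $H$, and $\Delta(w^{-1}x,x)=\Delta(w^{-1}x,w^{-1}x)=1$. Now apply (\ref{cass}) to both sides of (\ref{trans}).
\end{proof}

Objects attached to $H$ will carry a superscript $H$.

\begin{lem}\label{lef}
Let $\e$ be the split datum attached to $s$. Suppose $\varphi$ is distinguished in $\hat G$ and takes values in $\hat H$, so that $s\in A_\varphi$. Then
$$
\sum_\rho\tr\rho(s)\cdot r(\pi(\varphi,\rho))=\sum_{w\in W^H}w\cdot\sum_{\rho'}\dim\rho'\cdot r(\pi^H(\varphi,\rho')),
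$$
where $\rho$ and $\rho'$ run over the geometric representations of $A_\varphi$ and $A^H_\varphi$.
\end{lem}

\begin{proof}
By Theorem \ref{klem}(2), the coefficient of $\chi$ on the left is the trace of $s$ on $H_*(\BB_\varphi^\chi)$. There is no odd homology and $s$ has finite order. So the Lefschetz formula identifies this trace with the Euler characteristic of the fixed locus $(\BB_\varphi^\chi)^s$.

The fixed locus of $s$ in the flag variety of $\hat G$ is the disjoint union of the $\hat H$-orbits of the points $w^{-1}\hat Bw$, for $w\in W^H$. The map $B'\mapsto B'\cap\hat H$ identifies each orbit with the flag variety of $\hat H$. On the orbit indexed by $w$, the two resulting maps from $B'\cap\hat H$ to $\hat T$ differ by $w$. Since $t_\varphi$ and $u_\varphi$ lie in $\hat H$, we obtain
$$
(\BB_\varphi^\chi)^s\simeq\coprod_{w\in W^H}\BB_\varphi^{H,\,w^{-1}\chi}.
$$
By Theorem \ref{klem}(2) for $H$, the Euler characteristic of this union is the coefficient of $\chi$ on the right.
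\end{proof}

\section{Comparison of stable characters}\label{stable}

Fix a distinguished $\varphi$. For a split datum $\e$, let $X(\e,\varphi)$ be the set of $\hat H$-conjugacy classes of homomorphisms $\psi:\SL_2(\C)\to\hat H$ which are conjugate to $\varphi$ in $\hat G$. Each such $\psi$ is distinguished in $\hat H$. Conjugating $\psi$ to $\varphi$ carries $s$ to an element $s_\psi\in A_\varphi$, which is well defined up to conjugacy.

\begin{lem}\label{mass}
For every class function $c$ on $A_\varphi$,
$$
\sum_{\e\ \mathrm{split},\ s\neq1}\iota(\e)\sum_{\psi\in X(\e,\varphi)}\frac{c(s_\psi)}{|A^H_\psi|}=\frac1{|A_\varphi|}\sum_{x\in A_\varphi,\ x\neq1}c(x).
$$
\end{lem}

\begin{proof}
If $x\in A_\varphi$, then the center of $C_x^\circ$ centralizes $\varphi$ and is therefore finite. So $x$ is conjugate to the element $s$ of exactly one split datum $\e$.

Fix $\e$. Consider the commuting pairs consisting of a conjugate of $\varphi$ and a conjugate of $s$, up to conjugation by $\hat G_{\ad}$. They are classified by the conjugacy classes of $A_\varphi$ whose elements $x$ are conjugate to $s$. They are also classified by the $C_s$-orbits of conjugates $\psi$ of $\varphi$ with values in $\hat H$. The stabilizer of $\psi$ in $C_s$ is isomorphic to the centralizer $Z_{A_\varphi}(x)$, and its stabilizer in $C_s^\circ$ has order $z(\e)|A^H_\psi|$. Breaking one $C_s$-orbit into $C_s^\circ$-orbits gives
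$$
\sum_{\psi:\ s_\psi\sim x}\frac1{z(\e)|A^H_\psi|}=\frac{|\Out(\e)|}{|Z_{A_\varphi}(x)|}.
$$
Multiply by $c(x)/|\Out(\e)|$ and sum over the non-trivial conjugacy classes of $A_\varphi$.
\end{proof}

\begin{thm}\label{gram}
Let $\varphi_1$ and $\varphi_2$ be distinguished, and put $\pi_i=\pi(\varphi_i,\rho_i)$. If $\varphi_1$ and $\varphi_2$ are not conjugate, then $\langle\pi_1^{\st},\pi_2^{\st}\rangle=0$. If $\varphi_1=\varphi_2=\varphi$, then
$$
\langle\pi_1^{\st},\pi_2^{\st}\rangle=\frac{\dim\rho_1\cdot\dim\rho_2}{|A_\varphi|}.
$$
\end{thm}

\begin{cor}\label{ratio}
If $\varphi$ is distinguished and $\rho$ is geometric, then $\pi(\varphi,\rho)^{\st}=\dim\rho\cdot\pi(\varphi,1)^{\st}$.
\end{cor}

\begin{proof}[Proof of the theorem and the corollary]
The theorem implies the corollary, because it shows that the difference of the two sides has norm zero. We argue by induction on $\dim G$. Thus we may assume both statements for the group $H$ of any split datum with $s\neq1$, since $H$ is split semisimple of smaller dimension.

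Let $\pi=\pi(\varphi,\rho)$ with $\varphi$ distinguished. We first compute $\pi^\e$ for every $\e$ other than the datum $s=1$. If $\e$ is not split, then Lemma \ref{jac} and Corollary \ref{read} give $\langle\Tr_\e\Theta,\pi\rangle=0$ for all $\Theta\in\SE(\e)$. Hence $\pi^\e=0$.

Now let $\e$ be split with $s\neq1$, and let $\Theta\in\SE(H)$. By Theorem \ref{klem}(1) and Malcev's theorem, the constituents of $\Theta$ with cuspidal support contained in $\Omega_\varphi$ are among the discrete series $\pi^H(\psi,\rho')$ with $\psi\in X(\e,\varphi)$. Put $a_\psi=\langle\Theta,\pi^H(\psi,1)^{\st}\rangle$. As $\Theta$ is stable, the coefficient of $\pi^H(\psi,\rho')$ in $\Theta$ is
$$
\langle\Theta,\pi^H(\psi,\rho')\rangle=\langle\Theta,\pi^H(\psi,\rho')^{\st}\rangle=\dim\rho'\cdot a_\psi,
$$
by the corollary for $H$. Lemmas \ref{jac} and \ref{lef} now give
$$
r(\Tr_\e\Theta)_\varphi=\sum_\psi a_\psi\sum_{\rho_0}\tr\rho_0(s_\psi)\cdot r(\pi(\varphi,\rho_0)).
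$$
By Corollary \ref{read} we get $\langle\Tr_\e\Theta,\pi\rangle=\sum_\psi a_\psi\tr\rho(s_\psi)$. Since $\Theta$ was arbitrary,
$$
\pi^\e=\sum_{\psi\in X(\e,\varphi)}\overline{\tr\rho(s_\psi)}\cdot\pi^H(\psi,1)^{\st}.
$$
By the theorem for $H$, the vectors $\pi^H(\psi,1)^{\st}$ are pairwise orthogonal, with square norms $1/|A_\psi^H|$.

We insert this in Theorem \ref{arthur}(2). If $\varphi_1$ and $\varphi_2$ are not conjugate, then $\langle\pi_1,\pi_2\rangle=0$ and the sets $X(\e,\varphi_1)$ and $X(\e,\varphi_2)$ are disjoint. So $\langle\pi_1^{\st},\pi_2^{\st}\rangle=0$. If $\varphi_1=\varphi_2=\varphi$, then Lemma \ref{mass} gives
$$
\langle\pi_1,\pi_2\rangle=\langle\pi_1^{\st},\pi_2^{\st}\rangle+\frac1{|A_\varphi|}\sum_{x\neq1}\overline{\tr\rho_1(x)}\tr\rho_2(x).
$$
The left side is $1$ if $\rho_1\simeq\rho_2$ and $0$ otherwise. By the orthogonality relations for $A_\varphi$, the term $\langle\pi_1^{\st},\pi_2^{\st}\rangle$ must equal the missing term $x=1$ of the sum.
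\end{proof}

\begin{cor}\label{pairs}
If $G$ has type $G_2$, $F_4$, $E_7$ or $E_8$, then $G(k)$ has a linked pair of ratio $2$, $3$, $2$ or $6$ respectively.
\end{cor}

\begin{proof}
Take $u_\varphi$ in the distinguished class $G_2(a_1)$, $F_4(a_3)$, $E_7(a_5)$ or $E_8(a_7)$. Then $A_\varphi$ is $S_3$, $S_4$, $S_3$ or $S_5$. By the tables in \cite[13.3]{Car85}, all its irreducible representations are geometric, except possibly the sign character. Take $\rho$ of largest dimension.
\end{proof}

\section{The case of type $E_6$}\label{esix}

In type $E_6$ the group $A_\varphi$ is abelian for every distinguished $\varphi$. We therefore move to a Bernstein component whose Weyl group is of type $G_2$. Until Corollary \ref{sc}, $G$ is adjoint of type $E_6$, and its simple roots are numbered as in Bourbaki.

\subsection{The Bernstein component}

Let $P=MN$ be the standard parabolic subgroup for which $M$ has simple roots $\alpha_1,\alpha_3,\alpha_5,\alpha_6$. For $i=4,2$ let $L_i\supset M$ be the Levi subgroup obtained by adding $\alpha_i$. The adjoint groups are
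$$
M_{\ad}=\PGL_3\times\PGL_3,\qquad L_{4,\ad}=\PGL_6,\qquad L_{2,\ad}=M_{\ad}\times\PGL_2.
$$
The centers are split tori, so the maps to these groups are surjective on $k$-points. Identify the two factors of $M_{\ad}$ with the diagonal blocks of $\PGL_6$. Choose a supercuspidal representation $\tau$ of $\PGL_3(k)$, and let $\sigma$ be the pullback of $\tau\boxtimes\tau$ to $M(k)$.

We give $\nu\in X^*(M)\otimes\R$ the coordinates $(\nu_4,\nu_2)$, where $\nu_i=\langle\nu,\alpha_i^\vee\rangle$, and we write $[\nu]$ for the twist of $\sigma$ by $|\nu|$. The positive coroots outside $M$ restrict to the linear forms
$$
\Psi^+=\{\nu_4,\ \nu_2,\ \nu_4+\nu_2,\ 2\nu_4+\nu_2,\ 3\nu_4+\nu_2,\ 3\nu_4+2\nu_2\},
$$
a positive system of type $G_2$. Its Weyl group is $W(M)=N_G(M)/M$. It is generated by the reflections coming from $L_4$ and $L_2$, namely
$$
s_4(\nu)=(-\nu_4,\ 3\nu_4+\nu_2),\qquad s_2(\nu)=(\nu_4+\nu_2,\ -\nu_2).
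$$
Both fix $\sigma$. By \cite{BZ77}, $\Ind_M^{L_i}[\nu]$ is irreducible unless $\nu_i=\pm1$. Hence, for an irreducible representation $\omega$ of $G(k)$,
\begin{equation}\label{rank1}
\text{if $r_P(\omega)\geq[\nu]$ and $\nu_i\neq\pm1$, then $r_P(\omega)\geq[\nu]+[s_i\nu]$.}
\end{equation}

Put $\lambda=(0,1)$, $\lambda'=(1,-1)$ and $\lambda''=(-1,2)$. The orbit $W(M)\lambda$ is $\{\pm\lambda,\pm\lambda',\pm\lambda''\}$, and each of the six twists occurs twice in $r_P(\Ind_P^G[\lambda])$. By (\ref{rank1}), both copies of $[\lambda]$ belong to the same constituent of $\Ind_P^G[\lambda]$. We call this constituent $\pi$.

\begin{lem}\label{exps}
Every tempered constituent of $\Ind_P^G[\lambda]$ is a discrete series whose Jacquet module involves only $[\lambda]$ and $[\lambda']$. Moreover $r_P(\pi)\neq2[\lambda]$.
\end{lem}

\begin{proof}
The roots $\alpha_4$ and $\alpha_2$ project to positive multiples of $(2,-3)$ and $(-1,2)$. By Casselman's criterion, a constituent is tempered if and only if its exponents lie in the closed cone spanned by these vectors. It is a discrete series if and only if they lie in the open cone. The open cone contains $\lambda$ and $\lambda'$, while $-\lambda$, $-\lambda'$ and $-\lambda''$ lie outside the closed cone. By (\ref{rank1}), the exponent $\lambda''$ only occurs together with $s_2\lambda''=-\lambda''$. This proves the first claim.

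Suppose $r_P(\pi)=2[\lambda]$, and let $J$ be the Jacquet module before semisimplification. The Jacquet module of $\pi$ on $L_4$ is the irreducible representation $\Ind_M^{L_4}[\lambda]$, so the center of $L_4(k)$ acts on $J$ by scalars. The Jacquet module of $\pi$ on $L_2$ has two constituents, and both are Steinberg-isotypic for the group $\SL_2(k)$ attached to $\alpha_2$. The Steinberg representation of $\SL_2(k)$ has no self-extensions, so $\alpha_2^\vee(k^\times)$ also acts on $J$ by scalars. These two tori generate a subgroup of finite index in the center of $M(k)$. Thus $J$ has a central character, and since $\sigma$ is supercuspidal, $J$ is semisimple. Frobenius reciprocity now shows that the irreducible representation $\Ind_M^{L_4}[\lambda]$ has a two-dimensional endomorphism algebra, which is absurd.
\end{proof}

\subsection{Two endoscopic transfers}

Removing $\alpha_4$ or $\alpha_2$ from the extended Dynkin diagram gives split data $\e_3$ and $\e_2$, with
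$$
\hat H_3=(\SL_3\times\SL_3\times\SL_3)/\mu_3,\qquad\hat H_2=(\SL_6\times\SL_2)/\mu_2.
$$
In each case the last factor is the one containing the affine node, and $\mu_j$ maps isomorphically onto its center. We have $z(\e_j)=j$. The group $\Out(\e_2)$ is trivial, and $\Out(\e_3)$ has order three and permutes the factors cyclically. Both $H_3$ and $H_2$ have $M$ as a Levi subgroup. Their positive coroots outside $M$ restrict to
$$
\Psi_3^+=\{\nu_2,\ 3\nu_4+\nu_2,\ 3\nu_4+2\nu_2\},\qquad\Psi_2^+=\{\nu_4,\ 3\nu_4+2\nu_2\}.
$$
Let $P_j\subset H_j$ be the corresponding parabolic subgroup.

Let $\St_2(\tau)$ be the discrete series contained in $\tau|\det|^{1/2}\times\tau|\det|^{-1/2}$. Let $\Theta_3$ and $\Theta_2$ be the pullbacks of $\sigma\boxtimes\St$ and $\St_2(\tau)\boxtimes\St$ along $H_j\to H_{j,\ad}$. They are stable, since $H_{j,\ad}$ is a product of groups $\PGL_n$. They are also irreducible. Indeed, a non-trivial character of the cokernel of $H_j(k)\to H_{j,\ad}(k)$ is non-trivial on the last factor, and $\St$ has no non-trivial self-twist. The three $\Out(\e_3)$-conjugates of $\Theta_3$ are distinct discrete series. So Theorem \ref{arthur}(1) gives
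\begin{equation}\label{norms}
\langle\Xi_j,\Xi_j\rangle=j,\qquad\langle\Xi_2,\Xi_3\rangle=0,\qquad\Xi_j^{\st}=0,\qquad\text{where }\Xi_j=\Tr_{\e_j}\Theta_j.
\end{equation}
The Jacquet module $r_{P_j}(\Theta_j)$ is $[\nu]$, where $\nu$ is the point at which both simple forms of $\Psi_j^+$ equal $1$. That is, $r_{P_3}(\Theta_3)=[\lambda]$ and $r_{P_2}(\Theta_2)=[\lambda']$.

\begin{lem}\label{jacsix}
The supercuspidal parts of $r_P(\Xi_3)$ and $r_P(\Xi_2)$ are $2[\lambda]$ and $2[\lambda]+[\lambda']$ respectively.
\end{lem}

\begin{proof}
We follow the proof of Lemma \ref{jac}. Let $x\in M(k)$ be elliptic in $M$, strongly regular in $G$ and contracting for $P$. An element $y\in H_j(k)$ which matches $x$ is elliptic in a Levi subgroup $M'$ with center of rank two, and it is contracting for a parabolic subgroup with Levi factor $M'$. By (\ref{cass}), $\Phi_{\Theta_j}(y)=0$ unless $M'$ is conjugate to $M$. In that case we may assume that $y$ lies in $M(k)$ and is contracting for $P_j$.

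An element of $G(\bar k)$ which conjugates $y$ to $x$ preserves the maximal split subtorus of the centralizers, so it normalizes $M$. Hence the relevant stable classes are those of the $w^{-1}x$, where $w\in W(M)$ satisfies $w\Psi_j^+\subset\Psi^+$. Their transfer factors equal $1$ by section \ref{transfer}. So the characters of $r_P(\Xi_j)$ and $\sum_w w\cdot r_{P_j}(\Theta_j)$ agree at $x$.

By translating $x$ by central elements we can separate central characters. The two virtual representations then agree on the whole elliptic set of $M$, so they have the same supercuspidal part. Finally, the elements $w$ are $1,s_4$ for $j=3$, and $1,s_2,s_4s_2$ for $j=2$. We have $s_4\lambda=\lambda$ and $s_2\lambda'=\lambda$.
\end{proof}

\subsection{Conclusion}

\begin{prop}\label{adjoint}
The split adjoint group of type $E_6$ has a linked pair of ratio $2$.
\end{prop}

\begin{proof}
The $\Xi_j$ are combinations of tempered representations. By Lemma \ref{jacsix}, $\pi$ occurs in both with coefficient $1$, so $\pi$ is tempered. By Lemma \ref{exps}, $r_P(\pi)=2[\lambda]+n[\lambda']$ with $n\geq1$. As $[\lambda']$ does not occur in $r_P(\Xi_3)$, the induced representation has a second tempered constituent $\pi'$. Only two copies of $[\lambda']$ are available. Therefore $n=1$, $r_P(\pi')=[\lambda']$, and there is no third tempered constituent.

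It follows that $\pi'$ has coefficient $-1$ in $\Xi_3$ and $0$ in $\Xi_2$. Put $\Xi=\Xi_2+\Xi_3$. Then $\langle\Xi,\pi\rangle=2$ and $\langle\Xi,\pi'\rangle=-1$, while $\langle\Xi,\Xi\rangle=5$ by (\ref{norms}). So $\Xi-(2\pi-\pi')$ has norm zero, and $\Xi=2\pi-\pi'$. Since $\Xi^{\st}=0$, we get $\pi'^{\,\st}=2\pi^{\st}$.
\end{proof}

\begin{cor}\label{sc}
The split simply connected group $\tilde G$ of type $E_6$ has a linked pair of ratio at least $3/2$.
\end{cor}

\begin{proof}
Pullback along $\tilde G(k)\to G(k)$ commutes with averaging over stable classes. Indeed, for a maximal torus $S$ with preimage $\tilde S$, the map $H^1(k,\tilde S)\to\ker(H^1(k,S)\to H^1(k,G))$ is a surjective homomorphism. The cokernel of $\tilde G(k)\to G(k)$ is a finite abelian $3$-group. By Clifford theory, the pullback of a discrete series is a sum of $G(k)$-conjugate discrete series, and its length is a power of $3$. Conjugation by $G(k)$ preserves stable classes, so the summands have the same stable average. Thus a summand of $\pi$ and a summand of $\pi'$ form a linked pair of ratio $2\cdot3^n$ for some $n\in\mathbb{Z}$. If $n<0$, we exchange them.
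\end{proof}

\section{Comparison of traces}\label{traces}

We return to the global notation of the introduction. Choose two distinct finite places $v_1,v_2\notin V$ at which $G$ splits, and put $\Sigma=V\cup\{v_1,v_2\}$. Let $f_{v_1}$ be $(-1)^{\mathrm{rank}\,G}$ times Kottwitz's Euler--Poincar\'e function. By \cite[Thms. 2 and $2'$]{Kot88} it has the following properties.
\begin{itemize}
\item It is a pseudo-coefficient of the Steinberg representation $\St$. The only other irreducible unitary representation on which its trace is nonzero is the trivial one.
\item Its orbital integrals vanish except at elliptic semisimple elements.
\end{itemize}
Let $\omega$ be a supercuspidal representation of $G(F_{v_2})$, and let $f_{v_2}$ be a matrix coefficient of its contragredient with $\tr\omega(f_{v_2})=1$. Note that $f_{v_1}(1)$ and $f_{v_2}(1)$ are positive.

For irreducible representations $\Pi_V$ of $G(F_V)$ and $\xi$ of $G(\A^\Sigma)$ we abbreviate
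$$
m(\Pi_V,\xi)=m(\Pi_V\otimes\St\otimes\omega\otimes\xi).
$$
For $h\in C_c^\infty(G(F_V))$ and $g$ in the Hecke algebra of $G(\A^\Sigma)$, put
$$
I(h,g)=\sum_{\Pi_V,\ \xi}m(\Pi_V,\xi)\tr\Pi_V(h)\tr\xi(g).
$$
The sum converges absolutely, since test functions act on the cuspidal spectrum by trace class operators.

\begin{lem}\label{simple}
Let $f=h\otimes f_{v_1}\otimes f_{v_2}\otimes g$. Then $I(h,g)$ equals the elliptic part of the trace formula,
$$
T_e(f)=\sum_\gamma[G_\gamma(F):G_\gamma^\circ(F)]^{-1}\,\mathrm{vol}(G_\gamma^\circ(F)\backslash G_\gamma^\circ(\A))\,O_\gamma(f),
$$
where $\gamma$ runs over the elliptic semisimple conjugacy classes of $G(F)$.
\end{lem}

\begin{proof}
The function $f$ is cuspidal at two places, so the simple trace formula of \cite[\S7]{Art88} applies. Its geometric side reduces to $T_e(f)$ because of $f_{v_1}$. Its spectral side reduces to the trace on the cuspidal spectrum, because $f_{v_2}$ annihilates all properly induced representations. A cuspidal representation which is trivial at $v_1$ is one-dimensional by strong approximation, so it cannot have component $\omega$ at $v_2$.
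\end{proof}

\begin{lem}\label{vanish}
Let $h=\otimes_{v\in V}h_v$. If the strongly regular stable orbital integrals of some $h_v$ vanish, then $I(h,g)=0$ for all $g$.
\end{lem}

\begin{proof}
This is the argument of \cite{Kot88}; see also \cite{Lab99}. We may assume that $g$ is factorizable. The pre-stabilization of $T_e(f)$ (\cite[\S9]{Kot86}, and \cite{Lab04} when $G$ is not simply connected) writes it as a linear combination of products of local $\kappa$-orbital integrals $\prod_vO^{\kappa}_{\gamma_0}(f_v)$. Here $\gamma_0$ is an elliptic semisimple element of the quasi-split inner form, with connected centralizer $I_0$, and $\kappa$ lies in a subgroup of the finite group $(Z(\hat I_0)/Z(\hat G))^{\mathrm{Gal}_F}$.

The factor at $v_1$ vanishes unless $\gamma_0$ is elliptic at $v_1$. In that case $(Z(\hat I_0)/Z(\hat G))^{\mathrm{Gal}_{F_{v_1}}}$ is also finite, so a non-trivial $\kappa$ remains non-trivial at $v_1$. By Theorems 1 and 2 of \cite{Kot88}, the orbital integrals of $f_{v_1}$, taken with compatible measures and weighted by Kottwitz signs, are constant on the stable class of $\gamma_0$. So the factor at $v_1$ vanishes if $\kappa\neq1$.

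If $\kappa=1$, the factor at $v$ is the stable orbital integral of $h_v$ at $\gamma_0$. Stable orbital integrals at semisimple elements are stable distributions (\cite[\S3]{Kot88}, \cite[2.4]{LS90}), so this factor vanishes.
\end{proof}

By Corollary \ref{pairs}, Proposition \ref{adjoint} and Corollary \ref{sc}, we can choose for each $v\in V$ a linked pair $(\pi_v,\pi'_v)$ of ratio $d_v\geq d(G)$. Put
$$
\pi_V=\otimes_v\pi_v,\qquad\pi_V'=\otimes_v\pi_v',\qquad h_V=\otimes_vf_{\pi_v},\qquad h_V'=\otimes_vf_{\pi_v'},\qquad d_V=\prod_vd_v.
$$
Let $\NN$ be the set of non-tempered irreducible unitary representations of $G(F_V)$ on which $h_V$ or $h_V'$ has nonzero trace. It is finite by section \ref{chars}. We put $n(\xi)=\sum_{\Pi_V\in\NN}m(\Pi_V,\xi)$.

\begin{prop}\label{relation}
If $n(\xi)=0$, then $m(\pi'_V,\xi)=d_V\cdot m(\pi_V,\xi)$.
\end{prop}

\begin{proof}
The function $h_V'-d_Vh_V$ is a telescoping sum of pure tensors, each of which has a factor $f_{\pi'_v}-d_vf_{\pi_v}$. By Lemma \ref{vanish}, $I(h_V'-d_Vh_V,g)=0$ for all $g$. Linear independence of characters, in the form of \cite[Lem. 6.1]{LL79}, gives
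$$
\sum_{\Pi_V}m(\Pi_V,\xi)\tr\Pi_V(h_V'-d_Vh_V)=0
$$
for each $\xi$. When $n(\xi)=0$, only $\pi_V'$ and $\pi_V$ contribute to this sum.
\end{proof}

\section{Proof of the main result}\label{pf}

It remains to show that $\pi_V'$ occurs often and that the members of $\NN$ occur rarely. Choose a finite place $v_3\notin\Sigma$, and a decreasing sequence of compact open subgroups $K_i\subset G(F_{v_3})$ with trivial intersection. Choose a nonzero element $g_0$ of the Hecke algebra away from $\Sigma\cup\{v_3\}$, and put $g_i=1_{K_i}\otimes(g_0*g_0^*)$. Then $\tr\xi(g_i)\geq0$ for all unitary $\xi$. Define
$$
\mu_i(\Pi_V)=\sum_\xi m(\Pi_V,\xi)\tr\xi(g_i)\geq0.
$$

\begin{lem}\label{limit}
As $i\to\infty$, we have $\mu_i(\Pi_V)\to0$ for every $\Pi_V\in\NN$, while $\mu_i(\pi_V')$ has a positive limit.
\end{lem}

\begin{proof}
Fix $h$, and fix a faithful representation of $G$. The elements $\gamma$ which contribute to any of the $I(h,g_i)$ in Lemma \ref{simple} are conjugate into a fixed compact subset of $G(\A)$, so they have only finitely many characteristic polynomials. For large $i$, such a $\gamma$ can be conjugate into $K_i$ only if it is unipotent, and then $\gamma=1$ since $\gamma$ is semisimple. Hence there is a constant $c>0$, independent of $h$, such that
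\begin{equation}\label{planch}
\sum_{\Pi_V}\mu_i(\Pi_V)\tr\Pi_V(h)=c\cdot h(1)\qquad\text{for all large $i$.}
\end{equation}

Let $\Pi_V\in\NN$. It is not tempered, so it is not weakly contained in $L^2(G(F_V))$. Thus there is a function $h=h_0*h_0^*$ whose operator norm is $1$ on $\Pi_V$ and less than $1$ on $L^2(G(F_V))$. Its convolution powers $h^{*j}$ have non-negative trace on every unitary representation, and trace at least $1$ on $\Pi_V$. So (\ref{planch}) gives $\limsup_i\mu_i(\Pi_V)\leq c\cdot h^{*j}(1)$, and the right side tends to $0$ as $j\to\infty$.

Now take $h=h_V'$ in (\ref{planch}). Only $\pi_V'$ and the finitely many members of $\NN$ contribute, so $\mu_i(\pi_V')\to c\cdot h_V'(1)>0$.
\end{proof}

\begin{thm}\label{density}
Among the cusp forms counted by $\mu_i(\pi'_V)$, the proportion with multiplicity less than $d_V$ tends to zero. That is,
$$
\lim_{i\to\infty}\ \frac1{\mu_i(\pi_V')}\sum_{\xi:\ m(\pi_V',\xi)<d_V}m(\pi_V',\xi)\tr\xi(g_i)=0.
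$$
\end{thm}

\begin{proof}
Suppose $0<m(\pi'_V,\xi)<d_V$. Since $m(\pi_V,\xi)$ is an integer, Proposition \ref{relation} forces $n(\xi)\geq1$. So $m(\pi_V',\xi)\leq d_V\,n(\xi)$ for every term of the sum. The sum is therefore at most $d_V\sum_{\Pi_V\in\NN}\mu_i(\Pi_V)$, and we conclude by Lemma \ref{limit}.
\end{proof}

In particular some $\xi$ satisfies $m(\pi_V',\xi)\geq d_V\geq d(G)^{|V|}$. The representation $\Pi=\pi'_V\otimes\St\otimes\omega\otimes\xi$ proves Theorem \ref{main}.

\begin{rem}
We may take $g_0$ spherical wherever $G$ is unramified. Then $\Pi$ ramifies only in $V\cup\{v_1,v_2,v_3\}$ and at the ramified places of $G$. For example, every form of $E_8$ over $\mathbb{Q}$ has a cuspidal representation of multiplicity at least $6^n$ which is Iwahori-spherical at $n$ given primes and ramifies at no more than three further primes. The method gives no upper bound for $m(\Pi)$, and it says nothing about forms of level one.
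\end{rem}

\end{document}
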